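\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}

\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Nn}{\mathbb{N}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{The existential theory of absolute integral closures}
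\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Hilbert's tenth problem is unsolvable over the absolute integral closure of every Noetherian domain of dimension at least two, for instance over the entire algebraic functions of two variables and over the integral closure of $\Zz[t]$. Thus Rumely's decidability theorem holds for a finitely generated domain exactly when its dimension is at most one.
\end{abstract}

\maketitle

\section{Introduction}

The absolute integral closure $R^{int}$ of a domain $R$, often written $R^+$, consists of the roots of monic polynomials over $R$ in an algebraic closure of its fraction field. Rumely \cite{rumely} gave an algorithm that decides whether a system of polynomial equations has a solution in $\Zz^{int}$. The whole first-order theory of this ring is decidable \cite{vdd}, and so is that of $\Ff_p[t]^{int}$ \cite{vddm,ps}. Dupuy and Hrushovski \cite{dh} found a limit to this phenomenon: $k[t]^{int}$ interprets arithmetic unless the field $k$ is algebraic over a finite field. Their interpretation uses universal quantifiers, and does not address the solvability of equations. We show that Rumely's theorem itself fails as soon as the dimension exceeds one.

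\begin{thm}\label{main}
Let $R$ be a Noetherian domain of Krull dimension at least two. There are $s,t\in R$ such that no algorithm decides whether a finite system of polynomial equations with coefficients in $\Zz[s,t]$ has a solution in $R^{int}$.
\end{thm}

For $R=k[t_1,\ldots,t_n]$, with $k$ any field and $n\ge2$, one can take $t_1,t_2$. In particular no algorithm decides whether an affine scheme over the plane, defined over the prime field, has a finite multisection. In one variable the theorem applies to $\Zz[t]^{int}$, the entire algebraic functions that satisfy a monic equation with integer coefficients. We will also remove the parameters $s,t$, at the cost of two universal quantifiers. Combined with the results just quoted, this gives two classifications.

\begin{cor}\label{class}
\begin{enumerate}
\item Let $R$ be a finitely generated domain. Hilbert's tenth problem for $R^{int}$, with coefficients in $R$, is solvable if and only if $\dim R\le1$.
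\item Let $R$ be a domain of positive dimension, finitely generated over a field $k$. The first-order theory of $R^{int}$ is decidable if and only if $\dim R=1$ and $k$ is algebraic over a finite field.
\end{enumerate}
\end{cor}

The existential theory of $\Cc[t]^{int}$ is not settled here.

Proofs of unsolvability usually start from a discrete group of solutions, to a Pell equation or on an elliptic curve. Over an algebraically closed fraction field such groups are not at hand, so we attach numbers to solutions instead. A solution lies in a finite extension of $R$, and at a prime of height two this gives a normal surface singularity $B$. A point $P$ of an elliptic curve, with first coordinate $x_P/z_P$, then has the invariant $\length B/(x_P,z_P)$. This invariant is a quartic form in $P$, and is positive in a strong sense. As a result, one linear relation among such lengths forces a prescribed non-negative quartic form to have a rational zero. A divisibility condition makes the zero integral.

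The lengths are unbounded, and the remaining task is to express the linear relation by a system of bounded size. In positive residue characteristic we do this with a reciprocity law and a construction of units. In residue characteristic zero we replace the lengths by a coherent cohomology class, which survives in all finite covers. That second method is particular to characteristic zero, in view of \cite{hh,bhatt}.

The use of the multiples of a generic point of an elliptic curve goes back to Denef \cite{denef}, and was carried to two variables by Kim and Roush \cite{kr}. For infinite finitely generated rings themselves, unsolvability is now known \cite{kp,abhs}, but these results do not pass to $R^{int}$. As in \cite{dh}, our difficulty is to control all finite covers at once. The moves in \S\ref{links} are modelled on Weil reciprocity and on the calculus of Mennicke symbols \cite{bms}, and Lemma~\ref{units} is a Skolem problem in the sense of \cite{rumely,mb}, with added bounds on zeros and poles. The only undecidability result used for Theorem~\ref{main} is the Davis--Putnam--Robinson--Matiyasevich theorem over $\Zz$ \cite{mat}.

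\section{Elliptic curves, surface singularities and multiplicities}

Fix $p$, either $0$ or a prime; it will be the residue characteristic. We choose a ring $\fo$ and an elliptic curve $E$ over $\fo$, with Weierstrass coordinates $x/z$ and $y/z^2$:
\begin{equation}\label{E}
y^2+a_1xyz+a_3yz^2=x^3z+a_2x^2z^2+a_4xz^3+a_6z^4.
\end{equation}
Here $x,y,z$ have weights $1,2,1$. The map $(x:z)$ is a double cover $E\to\Pp^1$, and the origin is the only point with $z=0$.

If $p>0$, let $\fo=\Zz_{(p)}$, and take integers $a_i$ such that $E$ has good ordinary reduction at $p$. If $p=0$, let $\fo=\Zz[\alpha]$ with $\alpha^3=28$, and take $a_1=\alpha$, $a_3=1$, $a_2=a_4=a_6=0$. This curve has discriminant $1$. Its $j$-invariant $1792$ is not one of the thirteen rational singular moduli, so it has no complex multiplication. In both cases $H^1(E,\Oo_E)$ is free on the class $\eta$ of the cocycle $y/(xz)$, for the cover by $x\ne0$ and $z\neq0$.

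\begin{defn}
Let $A$ be an $\fo$-algebra with distinguished elements $s,t$, and let $U_A=\Spec A\smallsetminus V(s,t)$. A \emph{framed point} $P$ over $A$ is a solution $(x_P,y_P,z_P)\in A^3$ of \eqref{E}, together with a $2\times2$ matrix $N_P$ over $A$ that takes the vector $(x_P,z_P)$ to $(s^2,t^2)$. We put $\omega(P)=y_P\det N_P$.
\end{defn}

A framed point defines a morphism $U_A\to E$, also denoted by $P$. The graph of addition is closed in $E^3$. So for framed points, the relation $P+P'=P''$ on $U_A$ is expressed by a fixed finite set of polynomial equations over $\fo$.

Two functions $a,b$ with no common zero on $U_A$ give a Koszul sequence $0\to\Oo\to\Oo^2\to\Oo\to0$ there. Its boundary map
\[\partial_{a,b}:\Gamma(U_A,\Oo)\to H^1(U_A,\Oo)\]
takes $c$ to the class of $c/(ab)$, and has kernel $(a,b)\Gamma(U_A,\Oo)$. The matrix $N_P$ maps the sequence for $(s^2,t^2)$ to the sequence for $(x_P,z_P)$, by $\det N_P$ on the left and the identity on the right. Hence
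\begin{equation}\label{koszul}
P^*\eta=\partial_{x_P,z_P}(y_P)=\partial_{s^2,t^2}(\omega(P)).
\end{equation}

\subsection{Warmup: multiples on a cone}
Let $S$ be the quotient of $\fo[x,y,z]$ by \eqref{E}. For $m\ge1$, multiplication by $m$ induces a map $(x_m:z_m)$ on $\Pp^1_\fo$, given by the homogenized division polynomials \cite[Exercise 3.7]{silverman}. These are forms of degree $m^2$ in $\fo[x,z]$ with unit resultant, and
\[x_m\equiv x^{m^2},\qquad z_m\equiv0\pmod z.\]
Put $x_0=1$ and $z_0=0$. We will often use Sylvester's observation that the ideal generated by two binary forms of degrees $i,j\ge1$ with unit resultant contains every form of degree at least $i+j-1$.

\begin{lem}\label{cone}
Let $M\ge1$, and put $s=x_M$, $t=z_M$. Then $S$ is finite over $\fo[s,t]$. For $0\le m\le M$ there are framed points $\Pi_m$ over $S$, with coordinates $(x_m,y_m,z_m)$, such that $\Pi_m=m\Pi_1$ on $U_S$ and
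\[\omega(\Pi_m)\equiv m\,\omega(\Pi_1)\pmod{(s^2,t^2)}.\]
\end{lem}

\begin{proof}
Sylvester's observation shows that $S$ is finite over $\fo[s,t]$, that $V(s,t)=V(x,z)$, and that $s^2,t^2\in(x_m,z_m)$. As $S$ is free over $\fo[x,z]$, we have $\Gamma(U_S,\Oo)=S$. Let $\Pi_1=(x,y,z)$. The morphism $m\Pi_1$ lies over $(x_m:z_m)$, so it has coordinates $(x_m,y_m,z_m)$ for some $y_m\in S$. Finally $[m]^*\eta=m\eta$, and the congruence follows from \eqref{koszul}.
\end{proof}

Over a field $k$, the ideal $(x_m,z_m)$ has colength $m^4$ in $k[x,z]$. A linear relation among these colengths is thus a quartic equation in the multipliers, and the congruence in the lemma recovers $m$ itself. We must show that both phenomena persist on an arbitrary singularity, where the points are not given as multiples of one another.

\subsection{Exceptional curves}
A \emph{test ring} is an $\fo$-algebra $B$ which is a complete normal local domain of dimension two, with algebraically closed residue field $\kappa$ of characteristic $p$, and with a system of parameters $s,t$. For $a,b\in B$ put
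\[[a,b]=\length B/(a,b)\in\Nn\cup\{\infty\}.\]
If $a\ne0$, then $B/a$ has no embedded primes, and by \cite[A.2.7]{fulton}
\begin{equation}\label{sum}
[a,b]=\sum_{\fq}v_\fq(a)\length B/(\fq+bB),
\end{equation}
the sum being over the height one primes containing $a$. It follows that $[a,bb']=[a,b]+[a,b']$; this is also clear when $a=0$.

Suppose finitely many framed points over $B$ are given. By Lipman's resolution theorem \cite{lipman78}, there is a regular scheme $Y$, proper and birational over $\Spec B$, on which the maximal ideal and all the ideals $(x_P,z_P)$ become invertible. It is isomorphic to $U_B$ away from the closed fibre. Since $E\to\Pp^1$ is finite and $Y$ is normal, each $P$ extends to a morphism $Y\to E$.

The components $C_1,\ldots,C_l$ of the closed fibre are the \emph{exceptional curves}. Their intersection matrix is negative definite \cite[Lemma 14.1]{lipman69}. For an exceptional curve $C$, with normalization $\tilde C$, let
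\[H_C=E(\kappa(C))/E(\kappa)=\Hom(\operatorname{Jac}\tilde C,E_\kappa).\]
This group is torsion-free, and the degree is a positive definite quadratic form on it. We write $\deg_CP$ for the degree of $P|_C$.

\begin{lem}\label{formula}
There are rational numbers $\mu_k>0$ and $w_{kj}\ge0$, with $w_{kk}=1$, such that each of the given framed points satisfies
\[[x_P,z_P]=\sum_{k=1}^l\mu_k\Big(\sum_{j=1}^lw_{kj}\deg_{C_j}P\Big)^2.\]
\end{lem}

\begin{proof}
Write $(x_P,z_P)\Oo_Y=\Oo_Y(-D)$. The divisor $D$ is exceptional. As $\Oo_Y(-D)$ is the pullback of $\Oo_{\Pp^1}(1)$, we have $-D\cdot C=2\deg_CP$ for each exceptional curve $C$. Since $B$ is Cohen--Macaulay, $[x_P,z_P]$ is the multiplicity of the ideal $(x_P,z_P)$, which is $-D^2$ by \cite{ramanujam}. (For the unit ideal both numbers are $0$.)

Apply Gram--Schmidt orthogonalization to $C_1,\ldots,C_l$, obtaining $C_k'=C_k+\sum_{j<k}w_{kj}C_j$. Put $w_{kk}=1$ and $w_{kj}=0$ for $j>k$. Write $C'_k=Z^+-Z^-$ with $Z^\pm$ effective and without common components. Then $Z^-$ involves only $C_1,\ldots,C_{k-1}$, so
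\[0=C_k'\cdot Z^-=Z^+\cdot Z^--(Z^-)^2\ \ge\ -(Z^-)^2.\]
Thus $Z^-=0$, that is, $w_{kj}\ge0$. Now
\[-D^2=\sum_k\frac{(D\cdot C_k')^2}{-C_k'^2},\]
which is the formula with $\mu_k=-4/C_k'^2$.
\end{proof}

\begin{defn}
A quartic form $F\in\Zz[n_0,\ldots,n_r]$ is \emph{prepared} if it is non-negative on $\Rr^{r+1}$ and has no nonzero rational zero with $n_0=0$.

Let $Q_0,\ldots,Q_r$ be among the given framed points. They are \emph{aligned with $F$} if every exceptional curve $C$ satisfies one of the following:
\begin{enumerate}
\item all the $Q_i$ are constant on $C$;
\item $Q_0$ is not constant on $C$, and $F$ has a rational zero $(1,q_1,\ldots,q_r)$ with $Q_i=q_iQ_0$ in $H_C\otimes\Qq$ for all $i\geq 1$.
\end{enumerate}
\end{defn}

The next two lemmas give two ways of forcing alignment. For $v\in\Zz^{r+1}$ we write $v\cdot Q=\sum v_iQ_i$.

\begin{lem}\label{quartic}
Let $F$ be prepared, and suppose $cF(n)=\sum_vc_v(v\cdot n)^4$, where $c>0$ and $v$ runs over a finite subset of $\Zz^{r+1}$. Suppose the given framed points include points $P_v$ with $P_v=v\cdot Q$ on $U_B$, and
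\[\sum_vc_v\,[x_{P_v},z_{P_v}]=0.\]
Then $Q_0,\ldots,Q_r$ are aligned with $F$.
\end{lem}

\begin{proof}
Let $G$ be a positive semidefinite quadratic form on $\Rr^{r+1}$. Write $G(v)=\sum_j(v\cdot\ell_j)^2$. The span $W(G)$ of the $\ell_j$ is the orthogonal complement of the kernel of $G$, for the standard dot product. Let $\ell=\sum\gamma_j\ell_j$, where the $\gamma_j$ are independent standard Gaussian variables. Then $v\cdot\ell$ is Gaussian of variance $G(v)$, and its fourth moment is $3G(v)^2$. So
\[3\sum_vc_vG(v)^2=c\,\mathbb{E}\,F(\ell)\ge0,\]
with equality only if $F$ vanishes on $W(G)$.

Put $G_j(v)=\deg_{C_j}(v\cdot Q)$ and $G_k'=\sum_jw_{kj}G_j$. These are positive semidefinite rational forms. By Lemma~\ref{formula},
\[\sum_k\mu_k\sum_vc_vG_k'(v)^2=0.\]
Hence $F$ vanishes on each $W(G'_k)$. Since $G_k\le G_k'$, it vanishes on $W(G_k)$.

The space $W(G_k)$ is defined over $\Qq$ and $F$ is prepared, so $W(G_k)$ meets the hyperplane $n_0=0$ trivially. It is therefore zero, or else spanned by a rational zero $(1,q_1,\ldots,q_r)$ of $F$. The rational vectors in the kernel of $G_k$ are the linear relations among the $Q_i$ in $H_{C_k}\otimes\Qq$. So these two cases are the two alternatives in the definition.
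\end{proof}

\begin{lem}\label{coherent}
Assume $p=0$. Suppose $\nu_1,\ldots,\nu_r\in B$ satisfy $F(1,\nu_1,\ldots,\nu_r)=0$ and
\[\omega(Q_i)\equiv\nu_i\,\omega(Q_0)\pmod{(s^2,t^2)}\qquad(1\le i\le r).\]
Then $Q_0,\ldots,Q_r$ are aligned with $F$.
\end{lem}

\begin{proof}
We first recall why $H^1(Y,\Oo)\to H^1(U_B,\Oo)$ is injective. A class in the kernel has a cocycle $g_i-g_j$, for an open cover $(Y_i)$, with $g_i$ regular on $Y_i\cap U_B$. The $g_i$ have a common divisor of poles $D$, which is exceptional. On each component $C$ of $D$ they define a nonzero section of $\Oo(D)|_C$, so $D\cdot C\ge0$. Thus $D^2\ge0$, whence $D=0$ and the class is trivial.

By \eqref{koszul}, it follows that $Q_i^*\eta=\nu_iQ_0^*\eta$ on $Y$. So for each exceptional curve $C$ we have $Q_i^*\eta=\bar\nu_iQ_0^*\eta$ in $H^1(\tilde C,\Oo)$, where $\bar\nu_i\in\kappa$ is the residue of $\nu_i$.

The linear map $H_C\otimes\kappa\to H^1(\tilde C,\Oo)$, $P\mapsto P^*\eta$, is injective. Indeed, since $\End E_\kappa=\Zz$, any $e$ independent elements of $H_C$ define a surjection $\operatorname{Jac}\tilde C\to E_\kappa^e$; and in characteristic zero a surjection of abelian varieties is injective on $H^1(\Oo)$. Hence $Q_i\otimes1=Q_0\otimes\bar\nu_i$. If $Q_0=0$ in $H_C$, then all the $Q_i$ vanish in $H_C$. Otherwise the $\bar\nu_i$ are rational, and we take $q_i=\bar\nu_i$.
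\end{proof}

\begin{lem}\label{integral}
Suppose $Q_0,\ldots,Q_r$ are aligned with $F$, and are not all constant on some exceptional curve $C$. Suppose also that $z_{Q_0}$ divides $z_{Q_i}$ in $B$ for each $i$. Then $F$ has an integer zero with $n_0=1$.
\end{lem}

\begin{proof}
Alignment on $C$ gives a zero $(1,q_1,\ldots,q_r)$. Fix $i$; we show that $q_i\in\Zz$.

We claim that $Q_i(c)=0$ for every point $c\in C$ with $Q_0(c)=0$. Let $Z$ be the pullback of the zero section by $Q_0$, an effective divisor on $Y$. Let $\Phi$ be the connected component containing $c$ of the intersection of $Z$ with the closed fibre. On every curve in $\Phi$ the map $Q_0$ is constant, and by alignment so is $Q_i$. Thus $Q_i$ is constant on $\Phi$.

Some non-exceptional component $\Gamma$ of $Z$ meets $\Phi$. Otherwise the part $Z'$ of $Z$ supported in $\Phi$ would be nonzero and disjoint from $Z-Z'$. Then $Z'^2=Z\cdot Z'=0$, since $Q_0$ is constant on $\Phi$, contradicting negative definiteness. The generic point of $\Gamma$ lies in $U_B$. There $z_{Q_0}$ vanishes, hence so does $z_{Q_i}$. So $Q_i=0$ on $\Gamma$, and therefore on $\Phi$. This proves the claim.

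Write $q_i=a/b$ in lowest terms, with $b>0$. On $C$ the map $bQ_i-aQ_0$ is constant. As $Q_0|_C$ is surjective, the claim shows that the constant is $0$. Choose integers $j,k$ with $ja+kb=1$, and let $Q'=jQ_i+kQ_0$. On $C$ we have $Q_0=bQ'$ and $Q_i=aQ'$, and $Q'$ is surjective. By the claim again, every point of $E(\kappa)$ killed by $b$ is killed by $a$, and so is zero. But $E(\kappa)$ has points of every prime order, because $E_\kappa$ is ordinary when $p>0$. Hence $b=1$.
\end{proof}

\section{Diophantine equalities of multiplicities}\label{links}

To use Lemma~\ref{quartic} we need a positive existential condition that implies $[a,b]=[a',b']$, and that holds in the cases coming from Lemma~\ref{cone}.

\begin{defn}\label{linked}
In a ring with distinguished elements $s,t$, write $a\sim_hb$ if there are $w,u$ such that $s^2,t^2\in(h,w)$ and
\begin{equation}\label{cert}
u\mid w^{12},\qquad u\equiv w^6\pmod{h-w},\qquad ub\equiv w^6a\pmod h.
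\end{equation}
A \emph{move} replaces a pair $(h,a)$ by any pair generating the same ideal as $h$ and $b$, for some $b$ with $a\sim_hb$. A pair is \emph{linked} to another if it can be taken to it in three moves.
\end{defn}

Being linked is expressed by a fixed positive existential formula in $s,t$.

\begin{lem}\label{sound}
In a test ring, if $(a,b)$ is linked to $(a',b')$ then $[a,b]=[a',b']$.
\end{lem}

\begin{proof}
It suffices to show that $a\sim_hb$ implies $[h,a]=[h,b]$. Let $w,u$ be witnesses, so that $[h,w]<\infty$. If $w=0$ then $h$ is a unit and there is nothing to prove. Otherwise $u\neq0$, and every prime containing $u$ contains $w$. So \eqref{sum} gives $[u,h]=[u,h-w]$. By the first congruence,
\[[u,h]=[h-w,w^6]=6[h,w].\]
By the second, $[h,u]+[h,b]=6[h,w]+[h,a]$. We cancel the finite term.
\end{proof}

For the converse, let $(B,\fm)$ be a regular local ring of dimension two. Let $\ord$ be the $\fm$-adic valuation on its fraction field. Call nonzero $f,g\in\fm$ \emph{transversal} if their initial forms are coprime. They are then coprime in the factorial ring $B$. If their orders are $i,j$, Sylvester's observation and Nakayama's lemma give
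\begin{equation}\label{sylv}
\fm^k=f\fm^{k-i}+g\fm^{k-j}\qquad(k\ge i+j-1).
\end{equation}

\begin{lem}\label{units}
Assume $B/\fm$ is finite. Let $h$ be transversal to each of $w,a,b$, with $\ord h=\ord w$ and $\ord a=\ord b$. Then \eqref{cert} holds in $B^{int}$ for some $u\in B^{int}$.
\end{lem}

\begin{proof}
We will take $u=w^6\xi$, where $\xi$ is a root of a suitable polynomial. Let $n=\ord w$, and put
\[A_j=w^{-j}\fm^{nj},\qquad A=\bigcup_jA_j=\{f\in B[1/w]:\ord f\ge0\}.\]
Let $T=h/w$ and $\tau=T(T-1)$. The element $h(h-w)=w^2\tau$ has order $2n$ and is transversal to $w$. For $k\geq1$ and $j>2k$, applying \eqref{sylv} to $w$ and $(w^2\tau)^k$ gives $A_j=A_{j-1}+\tau^kA_{j-2k}$. Hence
\begin{equation}\label{reduce}
A=A_{2k}+\tau^kA\qquad(k\ge1).
\end{equation}

\emph{The residue of $\xi$.} By \eqref{sylv}, $aw\in b\fm^n+hB$ and $bw\in a\fm^n+hB$. So there are $g_0,g_1\in A_1$ with $bg_0\equiv a$ and $ag_1\equiv b$ modulo $hB[1/w]$. Since $b$ and $w$ are prime to $h$, we obtain $g_0g_1-1\in hB[1/w]\cap A=TA$. Put $g=g_0(1-T)+T$. Then $g$ is a unit modulo $\tau A$, and in $B[1/w]$
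\begin{equation}\label{g}
g\equiv1\pmod{h-w},\qquad bg\equiv a\pmod h.
\end{equation}
By \eqref{reduce}, $A/(\tau,w^2)$ is a finitely generated module over the finite ring $B/(h(h-w),w^2)$. So $g^{2d}\equiv1\pmod{(\tau,w^2)}$ for some $d\ge1$. Also $w^2A\subseteq\fm^{2n}+\tau A$, again by \eqref{reduce}. Thus $g^{2d}\equiv\varepsilon\pmod{\tau A}$ for a unit $\varepsilon$ of $B$.

\emph{The polynomial.} Let $L_e\subset A[X]$ be the $A$-module spanned by the polynomials $\tau^i(X-g)^{e-i}$, $0\le i\le e$. We have $L_eL_{e'}\subseteq L_{e+e'}$. Both $\tau$ and $\tau X=\tau(X-g)+g\tau$ lie in $L_1$, so $\tau^2X\in L_2$.

For $e\ge1$, the elements $\tau^ig^{e-i}$ with $i\ge1$ generate $\tau A$, because $(g,\tau)=A$. So $L_e$ contains a polynomial with $X^e$-coefficient $\beta$ and constant term $\beta'$ whenever $\beta'\equiv(-g)^e\beta\pmod{\tau A}$. This applies in particular to any $\beta,\beta'\in\tau A$. It also gives a polynomial
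\[\Psi=\sum_{i=0}^{2d}c_iX^i\in L_{2d}\quad\text{with}\quad c_{2d}=1,\quad c_0=\varepsilon.\]

We now improve the coefficients of $\Psi$, from the outside in. For $j=1,\ldots,d-1$ in turn, add to $\Psi$ an element of $(\tau^2X)^jL_{2d-2j}\subseteq L_{2d}$. This leaves $c_i$ unchanged for $i<j$ and $i>2d-j$. It can change $c_j$ and $c_{2d-j}$ by arbitrary elements of $\tau^{2j+1}A$. By \eqref{reduce}, we can therefore bring both into $A_{4j+2}\subseteq A_{6j}$. Lastly, adding an $A$-multiple of $(\tau^2X)^d$ brings $c_d$ into $A_{4d}$. So we may assume that
\[w^{6\min(i,\,2d-i)}c_i\in B\qquad(0\le i\le2d).\]

\emph{The root.} Let $\xi$ be a root of $\Psi$. By these bounds, and since $c_0$ and $c_{2d}$ are units, both $u=w^6\xi$ and $w^6/\xi$ are integral over $B$. Thus $u\mid w^{12}$. As $\Psi$ is a monic element of $L_{2d}$ of degree $2d$, the element $(\xi-g)/\tau$ is integral over $A$. By \eqref{g}, the elements
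\[\frac{u-w^6}{h-w},\qquad\frac{ub-w^6a}{h}\]
are therefore integral over $B[1/w]$. They are also integral over $B[1/(h(h-w))]$. So the coefficients of their minimal polynomials lie in both of these normal rings, whose intersection is $B$. Hence both elements belong to $B^{int}$.
\end{proof}

Note that the degree of $u$ over $B$ is not bounded by this proof, whereas the exponents in \eqref{cert} are. This is what allows a single formula to handle every $m$ in the next lemma.

\begin{lem}\label{chain}
Assume $p>0$. Let $B$ be an $\fo$-algebra which is a regular local ring of dimension two, with residue field $\Ff_p$ and maximal ideal $(x,z)$. Let $s=x_M$, $t=z_M$ and $D=M^2$, and choose $\rho\in B^{int}$ with $\rho^D=x$. Then for $1\le m\le M$, the pair $(x_m,z_m)$ is linked in $B^{int}$ to $(z^D,\rho^{m^4})$.
\end{lem}

\begin{proof}
Put $d=m^2\le D$. We make the following three moves.
\[
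\begin{array}{c|c|c|c|c}
h&a&b&w&\text{new pair}\\ \hline
x_m&z_m&z^d&z^d&(z^d,\ x_m)\\
z^d&x_m&x^d&x^d&(x^d-z^D,\ z^d)\\
x^d-z^D&z^d&\rho^{d^2}&z^D&(z^D,\ \rho^{d^2})
\end{array}
\]
In each row the new pair generates the ideal $(h,b)$, because $z^d\mid z^D$ and $\rho^{d^2}\mid x^d$. The three ideals $(h,w)$ are $(x_m,z^d)$, $(x^d,z^d)$ and $(x^d,z^D)$. Each is generated by two forms of degree at most $D$ with unit resultant, and so contains $s^2,t^2$.

In the first two rows Lemma~\ref{units} applies to $B$. In the third we apply it to $B[\rho,\sigma]$, where $\sigma^d=z$. This is a two-dimensional local ring with maximal ideal $(\rho,\sigma)$, so it is regular, with residue field $\Ff_p$. In it
\[h=\rho^{dD}-\sigma^{dD},\qquad w=\sigma^{dD},\qquad a=\sigma^{d^2},\qquad b=\rho^{d^2},\]
so the hypotheses hold.
\end{proof}

\section{Reductions}

We first put Hilbert's tenth problem in the form we need. The use of a Pell equation to exclude zeros at infinity is R.~M.~Robinson's device for homogeneous equations; see \cite[Chapter 7]{mat}.

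\begin{lem}\label{mrdp}
No algorithm decides whether a given prepared form has an integer zero with $n_0=1$. This remains true if we restrict to forms that have such a zero in $\Nn^{r+1}$ whenever they have one in $\Zz^{r+1}$.
\end{lem}

\begin{proof}
Given a polynomial equation over $\Zz$, replace each unknown by a difference of two, and introduce further unknowns for the monomials. This gives equations of degree at most two in $n_1,\ldots,n_e$, whose solvability in $\Nn$ and in $\Zz$ are both equivalent to the solvability of the given equation in $\Zz$. Homogenize them to quadratic equations using $n_0$, and add six unknowns subject to
\[a^2-2b^2=n_0^2,\qquad b^2=n_1^2+\cdots+n_e^2+y_1^2+y_2^2+y_3^2+y_4^2.\]
A rational solution with $n_0=0$ has $a=b=0$, and so is zero. A solution of the earlier equations in $\Nn$ with $n_0=1$ extends to the new unknowns, by taking a large solution of the Pell equation and applying Lagrange's theorem. Let $F$ be the sum of the squares of all these quadratic forms. The lemma now follows from the unsolvability of Hilbert's tenth problem over $\Zz$.
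\end{proof}

Let $R_0$ denote the polynomial ring $\Zz[s,t]$ if $p=0$. If $p>0$, let it denote either $\Ff_p[s,t]$, or $\Zz[t]$ with $s=p$.

\begin{thm}\label{system}
From a prepared form $F$ one can compute a finite system $\Sigma_F$ of polynomial equations over $\Zz[s,t]$ with the following properties.
\begin{enumerate}
\item[(a)] If $F$ has a zero in $\Nn^{r+1}$ with $n_0=1$, then $\Sigma_F$ has a solution in $R_0^{int}$.
\item[(b)] Suppose $\Sigma_F$ has a solution in a two-dimensional Noetherian local ring of residue characteristic $p$, in which $s,t$ is a system of parameters. Then $F$ has a zero in $\Zz^{r+1}$ with $n_0=1$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $I=\{0,\ldots,5\}^{r+1}$, $I^+=\{1,\ldots,5\}^{r+1}$ and $v^*=(5,\ldots,5)$. A polynomial of degree at most four vanishing on $I^+$ is zero. So the forms $(v\cdot n)^4$, $v\in I^+$, span all quartic forms, and we can compute integers $c>0$ and $c_v$ with
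\[cF(n)=\sum_{v\in I^+}c_v(v\cdot n)^4.\]

\emph{The system.} The unknowns include a framed point $P_v$ for each $v\in I$. Write $Q_0,\ldots,Q_r$ for those indexed by the standard basis vectors. We require:
\begin{enumerate}
\item[(i)] $P_v+P_{v'}=P_{v+v'}$ whenever $v,v',v+v'\in I$;
\item[(ii)] $x_{P_{v^*}}=s$ and $z_{P_{v^*}}=t$;
\item[(iii)] $z_{Q_0}$ divides $z_{Q_i}$ for each $i$.
\end{enumerate}
If $p=0$ we add unknowns $\nu_1,\ldots,\nu_r$, and require:
\begin{enumerate}
\item[(iv)] $F(1,\nu_1,\ldots,\nu_r)=0$, and $\omega(Q_i)\equiv\nu_i\omega(Q_0)\pmod{(s^2,t^2)}$ for $i\geq 1$.
\end{enumerate}
If $p>0$ we add unknowns $\lambda$ and $\zeta_v$, $v\in I^+$, and require instead:
\begin{enumerate}
\item[(iv$'$)] $(x_{P_v},z_{P_v})$ is linked to $(\lambda,\zeta_v)$ for $v\in I^+$, and $\prod_{c_v>0}\zeta_v^{c_v}=\prod_{c_v<0}\zeta_v^{-c_v}$.
\end{enumerate}
With further unknowns as witnesses, this is a system $\Sigma_F'$ of equations over $\fo[s,t]$.

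If $p=0$, we obtain $\Sigma_F$ by treating $\alpha$ as one more unknown, with $\alpha^3=28$. If $p>0$, we first multiply the equations by integers prime to $p$, so that their coefficients lie in $\Zz[s,t]$. We then replace each unknown $X$ by $X/\delta$, where $\delta=1+s\beta+t\beta'$ and $\beta,\beta'$ are new unknowns, and clear denominators.

\emph{Proof of} (a). Let $n$ be the zero, and put $M=v^*\cdot n$. Then $0\le v\cdot n\le M$ on $I$, and $v\cdot n\ge1$ on $I^+$. In the ring $S$ of Lemma~\ref{cone}, the points $P_v=\Pi_{v\cdot n}$ satisfy (i)--(iii).

If $p=0$, they satisfy (iv) with $\nu_i=n_i$. The domain $S$ has dimension three and is finite over its subring generated by $s,t$. So this subring is the polynomial ring $R_0$, and $S$ embeds in $R_0^{int}$.

If $p>0$, let $R_1$ be the localization of $R_0$ at the maximal ideal $(s,t)$, and let
\[B_0=R_1[x,z]/(x_M-s,\ z_M-t).\]
This ring is finite over $R_1$. Its closed fibre $\Ff_p[x,z]/(x_M,z_M)$ is local, so $B_0$ is local, with maximal ideal $(s,t,x,z)=(x,z)$ and residue field $\Ff_p$. By Krull's principal ideal theorem its dimension is at least two. Hence it is regular of dimension two and contains $R_1$, and we may identify $B_0^{int}$ with $R_1^{int}$.

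A choice of root $y$ of \eqref{E} gives a homomorphism $S\to R_1^{int}$ respecting $s$ and $t$. It carries the $P_v$ to a solution of (i)--(iii). By Lemma~\ref{chain}, condition (iv$'$) holds with $\lambda=z^D$ and $\zeta_v=\rho^{(v\cdot n)^4}$, since $\sum c_v(v\cdot n)^4=cF(n)=0$. Finally, $R_0/(s,t)$ is a field, so finitely many elements of $R_1^{int}$ have a common denominator $\delta\in1+(s,t)R_0$. This gives a solution of $\Sigma_F$ in $R_0^{int}$.

\emph{Proof of} (b). The given local ring has a flat Noetherian local extension whose maximal ideal is generated by the old one and whose residue field is algebraically closed \cite[$0_{\rm III}$, 10.3.1]{ega}. Complete this extension, divide by a minimal prime with two-dimensional quotient, and normalize. The result is a test ring $B$; when $p=0$, its $\fo$-algebra structure is given by the value of the unknown $\alpha$. When $p>0$, the element $\delta$ is a unit in $B$. So in either case $\Sigma'_F$ has a solution in $B$.

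Choose $Y$ for the framed points $P_v$. By (i), $P_v=v\cdot Q$. If $p=0$, the $Q_i$ are aligned with $F$ by Lemma~\ref{coherent}. If $p>0$, Lemma~\ref{sound} shows that $[\lambda,\zeta_v]=[x_{P_v},z_{P_v}]<\infty$. By additivity, the product relation in (iv$'$) gives $\sum c_v[x_{P_v},z_{P_v}]=0$. So the $Q_i$ are aligned with $F$ by Lemma~\ref{quartic}.

By (ii) we have $[x_{P_{v^*}},z_{P_{v^*}}]=[s,t]>0$. By Lemma~\ref{formula}, the $Q_i$ are therefore not all constant on some exceptional curve. With (iii), Lemma~\ref{integral} provides the required zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose a prime $\fp$ of $R$ of height two, and let $p$ be the characteristic of $R/\fp$. Choose $s,t\in R$ forming a system of parameters in $R_\fp$. If $p>0$ and $R$ has characteristic zero, take $s=p$; this is possible because $p$ is then a nonzero element of $\fp$. For the appropriate choice of $R_0$ we obtain a homomorphism $R_0\to R$. It extends to a homomorphism from $R_0^{int}$ to the algebraically closed fraction field of $R^{int}$, and the image lies in $R^{int}$.

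Let $F$ be as in the second sentence of Lemma~\ref{mrdp}. If $F$ has an integer zero with $n_0=1$, then $\Sigma_F$ is solvable in $R^{int}$ by Theorem~\ref{system}(a).

Conversely, a solution of $\Sigma_F$ in $R^{int}$ lies in a finite extension $R'$ of $R$. The ring $R'\otimes_RR_\fp$ has dimension two, so it has a maximal ideal of height two, which lies over $\fp$. In the localization at this ideal, $s,t$ is a system of parameters. By Theorem~\ref{system}(b), $F$ has an integer zero with $n_0=1$. The theorem follows from Lemma~\ref{mrdp}.
\end{proof}

\begin{prop}\label{without}
For $R$ as in Theorem~\ref{main}, the positive $\forall^2\exists$-theory of $R^{int}$, in the language of rings without parameters, is undecidable.
\end{prop}

\begin{proof}
Consider the sentence stating that $\Sigma_F$ is solvable for all $s,t$; when $R_0=\Zz[t]$, put $s=p$ and quantify over $t$ alone. Any choice of these elements in $R^{int}$ gives a homomorphism $R_0^{int}\to R^{int}$, as above. So the sentence is true if $F$ has an integer zero with $n_0=1$. If $F$ has none, it fails for the $s,t$ chosen in the preceding proof.
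\end{proof}

\begin{proof}[Proof of Corollary~\ref{class}]
Dimension at least two is covered by Theorem~\ref{main} and Proposition~\ref{without}. In (1), if $\dim R=0$ then $R^{int}$ is the algebraic closure of a finite field. If $\dim R=1$, the normalization of $R$ is a ring of $S$-integers in a global field, and the algorithm is the one supplied by Rumely's local-global principle \cite{rumely,mb,vddm}. In (2), if $\dim R=1$ then $R^{int}\cong k[t]^{int}$ by Noether normalization. This ring is decidable when $k$ is algebraic over a finite field \cite{vddm,ps}, and undecidable otherwise \cite{dh}.
\end{proof}

\subsection{Questions}
Is Hilbert's tenth problem solvable for $\Cc[t]^{int}$, with coefficients in $\Zz[t]$? Our obstruction lives at a single closed point of a surface, and has no counterpart on a curve.

Lemma~\ref{units} uses the finiteness of the residue field. Is there a Diophantine condition that implies equality of lengths and can replace linking in residue characteristic zero? It would give one proof for all cases.

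Does $\Ff_p[s,t]^{int}$, or $\Zz[t]^{int}$, interpret the ring $\Zz$? The systems $\Sigma_F$ give a reduction, but not an interpretation.

\end{document}
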